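\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\oti}{\otimes}
\newcommand{\rti}{\rtimes}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Classification of ultrapowers of injective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L36; Secondary 46L55, 37A40, 03C66}
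\keywords{Ultrapower, type III$_0$ factor, flow of weights}

\begin{abstract}
We determine when two injective factors have isomorphic Ocneanu ultrapowers. In type III$_0$, this happens exactly when their flows of weights have a common relatively measure preserving extension. As applications, we classify the first-order theories of injective type III$_0$ factors with a state, and show that the ultrapowers cannot be classified by countable structures.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Connes, Krieger and Haagerup \cite{Co76,Kr,Ha}, an injective factor with separable predual is determined by its type, except in type III$_0$, where the flow of weights is a complete invariant. Ultrapowers were among the tools of this classification, and they are now studied for their own sake. A basic problem is to decide when two factors have isomorphic ultrapowers. For type II$_1$ factors it is central to their model theory \cite{FHS,BCI}. For type III factors one uses Ocneanu's ultrapower \cite{Oc}, whose structure was analysed by Ando and Haagerup \cite{AH}. Goldbring and Houdayer \cite{GH} studied the problem in type III$_\lambda$ with $0<\lambda\leq1$.

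For an injective factor $M$ that is not of type III$_0$, the answer can be read off from \cite{AH}: the ultrapower $M^\om$ is a factor of the same type, so it remembers $M$. In type III$_0$, however, $M^\om$ is not a factor, and its flow of weights is a non-ergodic flow on a non-separable algebra. To our knowledge, it has remained open how much of the flow of weights of $M$ is remembered by $M^\om$, and even whether two non-isomorphic injective factors can have isomorphic ultrapowers.

This paper settles the problem. Call two flows \emph{similar} if they have a common relatively measure preserving extension. Our main theorem (Theorem \ref{thm:main}) says that two injective type III$_0$ factors have isomorphic ultrapowers if and only if their flows of weights are similar. This holds for every free ultrafilter on $\N$, without the continuum hypothesis. We then treat factors with a state: the first-order theory is determined by, and determines, the law of a Radon--Nikodym cocycle on the flow of weights (Theorem \ref{thm:states}). It also follows that no injective type III$_0$ factor is determined by its ultrapower, and that the ultrapowers still admit no classification by countable structures.

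The key idea is taken from Tomatsu \cite{To}: the ultrapower of a crossed product by a trace scaling flow is the crossed product of the equicontinuous part of the ultrapower. We use it in both directions. It shows that the flow of weights of $M^\om$ is a relatively measure preserving extension of that of $M$. It also turns an \emph{approximate} conjugacy of trace scaling flows into an \emph{exact} isomorphism of ultrapowers, although the crossed products themselves need not be isomorphic.

Several other ideas are borrowed. Similarity is the nonsingular form of Aaronson's notion for infinite measure preserving transformations \cite[Chapter 3]{Aa}. Our approximate conjugacies come from a tower argument in the manner of Halmos' conjugacy lemma; see \cite[Section 18]{BBHU} for its model theoretic use in the probability preserving case. The closest earlier work on type III$_0$ is that of Haagerup and Musat \cite{HM}, who compare injective factors up to completely bounded isomorphism of preduals. We take from them the use of asymptotically invariant states to separate flows. Turbulence was applied to the isomorphism problem for injective factors by Sasyk and T\"ornquist \cite{ST}.

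\section{Preliminary}

\subsection{Ultrapower and equicontinuous part}
We follow \cite{AH,MT,To}. Throughout, $\om$ is a free ultrafilter on $\N$, von Neumann algebras are $\sigma$-finite, and subalgebras are unital. An \emph{expectation} is a faithful normal conditional expectation. A \emph{flow} is a continuous action of $\R$.

Let $\vph$ be a faithful normal state on $M$, and put $\|x\|_\vph^\sharp:=\vph(x^*x+xx^*)^{1/2}$. Let $\mathscr{I}_\om(M)$ be the set of bounded sequences $(x^n)$ with $\lim_{n\to\om}\|x^n\|_\vph^\sharp=0$. Let $\mathscr{M}^\om(M)$ be the set of bounded sequences that multiply $\mathscr{I}_\om(M)$ into itself from both sides. The ultrapower is
\[
M^\om:=\mathscr{M}^\om(M)/\mathscr{I}_\om(M).
\]
It does not depend on $\vph$, and it contains $M$ as the constant sequences. The $\sigma$-weak limit along $\om$ gives an expectation $E_M\colon M^\om\to M$. We write $\psi^\om:=\psi\circ E_M$ for a normal weight $\psi$ on $M$.

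Let $\theta$ be a flow on $M$. A bounded sequence $(x^n)$ is \emph{equicontinuous} \cite{Ki,MT} if for each $\vep>0$ there are $\delta>0$ and $W\in\om$ such that
\[
\|\theta_t(x^n)-x^n\|_\vph^\sharp<\vep\qquad\text{for }|t|<\delta,\ n\in W.
\]
The equicontinuous sequences in $\mathscr{M}^\om(M)$ define a von Neumann algebra $M_\theta^\om$ with $M\subset M_\theta^\om\subset M^\om$. It carries the flow $\theta_t^\om((x^n)^\om):=(\theta_t(x^n))^\om$, and the restriction of $E_M$ to it is equivariant.

\subsection{Core and flow of weights}
See \cite{CT} and \cite[Chapter XII]{Ta} for this subsection. Let $\widetilde M$ be the continuous core of $M$, with its dual flow $\theta$ and its trace $\Tr$, so that $\Tr\circ\theta_s=e^{-s}\Tr$. The \emph{flow of weights} $\cF(M)$ is the center $Z(\widetilde M)$ with the flow $\theta$. These objects are functorial for isomorphisms.

For a normal state $\vph$ on $M$, let $h_\vph$ be the density of its dual weight with respect to $\Tr$, and put $e_\vph:=1_{(1,\infty)}(h_\vph)$. Haagerup and St\o rmer associate with $\vph$ the normal state
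\[
\widehat\vph(z):=\Tr(e_\vph z),\qquad z\in\cF(M).
\]

\begin{thm}[{\cite[Main Theorem]{HS}}]\label{thm:HS}
Let $\chi_1,\chi_2$ be normal states on a von Neumann algebra $P$ with separable predual. Then
\[
\inf_u\|\chi_1\circ\Ad u-\chi_2\|=\|\widehat\chi_1-\widehat\chi_2\|,
\]
where $u$ runs over the unitaries of $P$.
\end{thm}

If $M$ is a type III$_0$ factor, then $\widehat\vph$ is faithful. Indeed, $\theta_s(e_\vph)\leq e_\vph$ for $s\geq0$, so the support $z$ of $\widehat\vph$ satisfies $\theta_s(z)\leq z$. The flow of weights is conservative and ergodic, whence $z=1$.

An expectation $E\colon P\to M$ gives an inclusion $\widetilde M\subset\widetilde P$. It extends to an equivariant trace preserving expectation $\widetilde E\colon\widetilde P\to\widetilde M$, and $h_{\vph\circ E}=h_\vph$. Since $\widetilde E$ is a bimodule map, it sends $\cF(P)$ into $\cF(M)$, and
\begin{equation}\label{eq:hat}
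\widehat{\vph\circ E}=\widehat\vph\circ\widetilde E\quad\text{on }\cF(P).
\end{equation}

By a \emph{scaling system} we mean a triple $(N,\theta,\tau)$, where $N$ is properly infinite, $\tau$ is a faithful normal semifinite trace, and $\theta$ is a flow with $\tau\circ\theta_s=e^{-s}\tau$. Every properly infinite $M$ is of the form $N\rti_\theta\R$ for a scaling system. The modular group of the dual weight of $\tau$ is the dual action. Hence Takesaki duality identifies $\widetilde M$ with $N\oti B(L^2(\R))$, and $\cF(M)$ with $(Z(N),\theta)$.

This identification is natural in the following sense. Let $N\subset N_1$ be an equivariant inclusion of scaling systems, with an equivariant expectation $E$ such that $\tau_1=\tau\circ E$. Then $E^\rti(x\lambda(s)):=E(x)\lambda(s)$ defines an expectation from $N_1\rti\R$ onto $N\rti\R$ that preserves the dual weights. So the corresponding inclusion of cores and its expectation are
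\begin{equation}\label{eq:nat}
N\oti B(L^2(\R))\subset N_1\oti B(L^2(\R)),\qquad \widetilde{E^\rti}=E\oti\id.
\end{equation}

\begin{thm}[{\cite[Theorems 3.6 and 4.1]{To}}]\label{thm:To}
Let $(N,\theta,\tau)$ be a scaling system with separable predual, and put $M:=N\rti_\theta\R$. Then $(N_\theta^\om,\theta^\om,\tau^\om)$ is a scaling system, and there is an isomorphism
\[
N_\theta^\om\rti_{\theta^\om}\R\cong M^\om
\]
sending $(x^n)^\om\lambda(s)$ to $(x^n\lambda(s))^\om$.
\end{thm}

Comparing values on the elements $(x^n)^\om\lambda(s)$, we see that under this isomorphism
\begin{equation}\label{eq:EM}
E_M=(E_N|_{N_\theta^\om})^\rti.
\end{equation}

\section{Main result}

\subsection{Extensions of flows}
An \emph{abelian flow} is an abelian von Neumann algebra $A$ with a flow $\theta$. We call it \emph{separable} if $A_*$ is separable. Then $A=L^\infty(Y,\mu)$ and $\theta_t(a)=a\circ F_{-t}$ for a nonsingular Borel flow $F$ on a standard probability space. It is \emph{properly ergodic} if it is ergodic and every orbit is null. The flows of weights of type III$_0$ factors with separable predual are exactly the separable properly ergodic flows.

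\begin{defn}
An abelian flow $C$ is an \emph{extension} of an abelian flow $A$ if we are given an equivariant embedding $A\subset C$ and an equivariant expectation $E\colon C\to A$. Two abelian flows are \emph{similar} if they have a common extension.
\end{defn}

Thus our extensions are always relatively measure preserving. They need not be ergodic. If $C$ is a common extension of $A_1$ and $A_2$, then so is its subalgebra $A_1\vee A_2$. Hence similar separable flows have a separable common extension.

\begin{exam}\label{exam:pmp}
If $B$ has a faithful invariant normal state, then $A\oti B$ with the diagonal flow is an extension of $A$. So any two flows with faithful invariant normal states are similar. Conversely, if $A_1$ has such a state $\mu$ and $C$ is a common extension of $A_1$ and $A_2$, then the restriction of $\mu\circ E_1$ is such a state on $A_2$.
\end{exam}

For a faithful normal state $\mu$ on an abelian flow $A$, put
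\[
c_\mu(t):=\log\frac{d(\mu\circ\theta_t)}{d\mu},
\qquad\text{so that}\qquad
c_\mu(s+t)=c_\mu(s)+\theta_{-s}(c_\mu(t)).
\]
The \emph{Radon--Nikodym law} of $\mu$ is the family of joint distributions of $c_\mu(t_1),\dots,c_\mu(t_k)$ under $\mu$, for all $k\in\N$ and $t_1,\dots,t_k\in\R$. For an extension $E\colon C\to A$ we have $\mu\circ E\circ\theta_t=\mu\circ\theta_t\circ E$, and hence
\begin{equation}\label{eq:RN}
c_{\mu\circ E}(t)=c_\mu(t).
\end{equation}

The algebra $A_0$ in the next proof is the usual Radon--Nikodym factor (cf.\ \cite{NZ}).

\begin{lem}\label{lem:law}
Let $\mu_i$ be a faithful normal state on a separable abelian flow $A_i$, $i=1,2$. Then $\mu_1$ and $\mu_2$ have the same Radon--Nikodym law if and only if there is a separable common extension $E_i\colon C\to A_i$ with $\mu_1\circ E_1=\mu_2\circ E_2$.
\end{lem}
\begin{proof}
The ``if'' part follows from \eqref{eq:RN}.

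Suppose that the laws agree. The subalgebra of $A_i$ generated by all $c_{\mu_i}(t)$ is invariant, by the cocycle identity. The map $c_{\mu_1}(t)\mapsto c_{\mu_2}(t)$ extends to a state preserving isomorphism between these two subalgebras, and it is equivariant by the same identity. We identify them and write $A_0$, $\mu_0$ and $c(t)$.

Let $P_i\colon A_i\to A_0$ be the $\mu_i$-preserving expectation. Since $c(t)$ is affiliated with $A_0$, both $P_i$ and $\theta_{-t}\circ P_i\circ\theta_t$ preserve $\mu_i\circ\theta_t$. So they coincide, and $P_i$ is equivariant.

Let $(C,\rho)$ be the relatively independent product of $A_1$ and $A_2$ over $A_0$. It is generated by $A_1$ and $A_2$, and
\[
\rho(a_1a_2)=\mu_0(P_1(a_1)P_2(a_2)),\qquad a_i\in A_i.
\]
We have $\rho(\theta_t(a_1)\theta_t(a_2))=\rho(e^{c(t)}a_1a_2)$, so the diagonal action is a well defined flow on $C$. The $\rho$-preserving expectations onto $A_1$ and $A_2$ are given by $E_1(a_1a_2)=a_1P_2(a_2)$ and $E_2(a_1a_2)=P_1(a_1)a_2$. They are equivariant, and $\mu_i\circ E_i=\rho$.
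\end{proof}

Now let $E\colon C\to A$ be a separable extension of a separable properly ergodic flow. Fix a faithful normal state $\mu$ on $A$, and put $\rho:=\mu\circ E$. Realize $A$ by a flow $F$ on $(Y,\mu)$, and $C$ by a flow $G$ on $(Z,\rho)$. After discarding an invariant null set, the inclusion is given by an equivariant Borel map $\pi\colon Z\to Y$ with $\pi_*\rho=\mu$ \cite[Appendix B]{Zi}. The following lemma says that $\pi$ can be approximated by isomorphisms that are almost equivariant.

\begin{lem}\label{lem:tower}
There are nonsingular isomorphisms $\phi_n\colon Y\to Z$ and Borel sets $D_n\subset Z$ with the following properties.
\begin{enumerate}
\item $\|(\phi_n)_*(h\mu)-(h\circ\pi)\rho\|\to0$ for every $h\in L^1(Y,\mu)$.
\item $\rho(D_n)\to1$, and $\phi_n^{-1}\circ G_t=F_t\circ\phi_n^{-1}$ a.e.\ on $D_n$ whenever $|t|\leq n$.
\end{enumerate}
\end{lem}
\begin{proof}
Take Borel functions $h_1=1,h_2,h_3,\dots$ on $Y$, bounded by $1$, whose span is dense in $L^1(Y,\mu)$. It suffices to obtain (1) for these functions. Fix $n$ and put $\vep:=1/n$.

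We first cut $Y$ into columns. We may assume that $F$ is built under a ceiling function, bounded below by a positive constant, over an ergodic transformation of a non-atomic space $B_0$ (\cite{Ku}, \cite[Section XII.3]{Ta}). Take a decreasing sequence of non-null subsets of $B_0$ with empty intersection. A bounded orbit segment meets $B_0$ in finitely many points. So some member $B$ of this sequence satisfies
\[
\mu(W)<\vep,\qquad\text{where } W:=\{F_tb\mid b\in B,\ |t|\leq n+1\}.
\]
Let $r$ be the return time to $B$, and put $B':=\pi^{-1}(B)$. Writing $(b,s)$ for $F_sb$ and $(b',s)$ for $G_sb'$, we have, up to invariant null sets,
\begin{align*}
Y&=\{(b,s)\mid b\in B,\ 0\leq s<r(b)\},\\
Z&=\{(b',s)\mid b'\in B',\ 0\leq s<r(\pi b')\}.
\end{align*}

Let $\beta$ and $\beta'$ be the images of $\mu$ and $\rho$ on $B$ and $B'$. Then $\pi_*\beta'=\beta$. As $\beta$ is non-atomic, so is $\beta'$. By quasi-invariance,
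\[
d\mu=f(b,s)\,ds\,d\beta(b),\qquad d\rho=f'(b',s)\,ds\,d\beta'(b'),
\]
where $f(b,\cdot)$ and $f'(b',\cdot)$ are strictly positive probability densities on the columns. By \eqref{eq:RN} and Fubini's theorem, for a.e.\ $b'$ we have
\[
\frac{f'(b',s+t)}{f'(b',s)}=\frac{f(\pi b',s+t)}{f(\pi b',s)}
\]
for a.e.\ $(s,t)$ such that $s$ and $s+t$ lie in the column. So the two probability densities are proportional, and therefore
\begin{equation}\label{eq:dens}
f'(b',s)=f(\pi b',s)\quad\text{a.e.}
\end{equation}

Next we match the columns. Extending by zero, we regard $(h_kf)(b,\cdot)$ as an element of the separable space $L^1(\R_+)$. Up to a null set, there is a countable partition of $B$ into non-null Borel sets $B_j$, with positive rationals $q_j$, such that for $b,b_1\in B_j$ and $k\leq n$,
\begin{gather*}
q_j<r(b)<q_j+1,\qquad \int_{q_j}^{r(b)}f(b,s)\,ds<\vep,\\
\|(h_kf)(b,\cdot)-(h_kf)(b_1,\cdot)\|_1<\vep.
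\end{gather*}
The spaces $(B_j,\beta)$ and $(\pi^{-1}(B_j),\beta')$ are standard and non-atomic, and they have the same mass. So there is a measure preserving isomorphism $\kappa\colon B\to B'$ with $\kappa(B_j)=\pi^{-1}(B_j)$ for all $j$. Put
\[
\phi_n(b,s):=(\kappa b,s)\qquad\text{for }b\in B_j,\ 0\leq s<q_j.
\]
The remaining parts of $Y$ and $Z$ are non-atomic, and their measures lie strictly between $0$ and $\vep$. We extend $\phi_n$ by any nonsingular isomorphism between them.

On the part of $Z$ below the levels $q_j$, the measures $(\phi_n)_*(h_k\mu)$ and $(h_k\circ\pi)\rho$ have the densities $(h_kf)(\kappa^{-1}b',s)$ and $(h_kf)(\pi b',s)$, by \eqref{eq:dens}. The points $\kappa^{-1}b'$ and $\pi b'$ lie in the same $B_j$. On the rest of $Z$, each of the two measures has total variation at most $\vep$. Hence
\[
\|(\phi_n)_*(h_k\mu)-(h_k\circ\pi)\rho\|\leq3\vep\qquad\text{for }k\leq n.
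\]
This proves (1).

Put $D_n:=\phi_n(Y\setminus W)$. The case $k=1$ gives $\rho(D_n)\geq1-4\vep$. If $(b,s)\notin W$ and $b\in B_j$, then $0<s+t<r(b)-1<q_j$ for $|t|\leq n$. Thus $\phi_n(F_t(b,s))=(\kappa b,s+t)=G_t\phi_n(b,s)$, which proves (2).
\end{proof}

\subsection{From flows to ultrapowers}
We use a standard construction of an algebra with a prescribed flow of weights. Let $(Q,\gamma,\tau_Q)$ be the core of the injective type III$_1$ factor. Thus $Q$ is an injective type II$_\infty$ factor, and $\tau_Q\circ\gamma_s=e^{-s}\tau_Q$.

For a standard probability space $(Y,\mu)$, consider $L^\infty(Y,\mu)\oti Q$ with the trace $\mu\oti\tau_Q$. A real Borel function $a$ on $Y$ defines an automorphism $\Gamma_a$ by $(\Gamma_ax)(y):=\gamma_{a(y)}(x(y))$. For $h\in L^1(Y,\mu)$ and $\chi\in Q_*$, we have
\begin{equation}\label{eq:Gamma}
\|(h\mu\oti\chi)\circ\Gamma_a-h\mu\oti\chi\|\leq\int_Y|h(y)|\,\|\chi\circ\gamma_{a(y)}-\chi\|\,d\mu(y).
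\end{equation}
The right-hand side tends to $0$ as $a\to0$ in measure.

For a nonsingular isomorphism $\phi\colon(Y,\mu)\to(Z,\rho)$, put
\[
a_\phi:=\log\frac{d\rho}{d\phi_*\mu},\qquad \phi^Q(x):=\Gamma_{a_\phi}(x\circ\phi^{-1}).
\]
Then $\phi^Q$ is a trace preserving isomorphism from $L^\infty(Y)\oti Q$ onto $L^\infty(Z)\oti Q$, and it commutes with $\id\oti\gamma_s$. The chain rule gives $(\phi_1\circ\phi_2)^Q=\phi_1^Q\circ\phi_2^Q$. The construction is also local:
\begin{equation}\label{eq:local}
\phi_1^{-1}=\phi_2^{-1}\text{ a.e.\ on }D
\quad\Longrightarrow\quad
1_D\,\phi_1^Q(x)=1_D\,\phi_2^Q(x)\text{ for all }x.
\end{equation}

Let $A=L^\infty(Y,\mu)$ be a separable abelian flow, given by $F$. Put
\[
N_A:=A\oti Q,\qquad \theta_t:=F_t^Q\circ(\id\oti\gamma_t),\qquad M_A:=N_A\rti_\theta\R.
\]
The action $\theta$ is continuous by \eqref{eq:Gamma}. So $(N_A,\theta,\mu\oti\tau_Q)$ is a scaling system, and $M_A$ is an injective von Neumann algebra with $\cF(M_A)=A$. If $\mu$ is replaced by an equivalent measure, then $\id_Y^Q$ is an isomorphism between the two scaling systems, and it is the identity on $A$. We may therefore choose $\mu$ freely. By the Connes--Krieger theorem \cite{Co76,Kr}, every injective type III$_0$ factor $M$ with separable predual is isomorphic to $M_{\cF(M)}$.

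Let $E\colon C\to A$ be a separable extension, and use the states $\mu$ and $\rho=\mu\circ E$. By \eqref{eq:RN}, $a_{G_t}=a_{F_t}\circ\pi$. Hence the inclusion $N_A\subset N_C$ is equivariant, and so is the trace preserving expectation $E\oti\id$. We obtain an inclusion $M_A\subset M_C$ with the expectation
\[
\cE:=(E\oti\id)^\rti.
\]
By \eqref{eq:hat} and \eqref{eq:nat}, every normal state $\vph$ on $M_A$ satisfies
\begin{equation}\label{eq:hatext}
\widehat{\vph\circ\cE}=\widehat\vph\circ E.
\end{equation}

\begin{lem}\label{lem:seq}
Let $\psi_i$ be a faithful normal state on $N_i$, $i=1,2$. Let $\Phi_n\colon N_1\to N_2$ be isomorphisms with $\|\psi_2\circ\Phi_n-\psi_1\|\to0$.
\begin{enumerate}
\item The formula $\Phi((x^n)^\om):=(\Phi_n(x^n))^\om$ defines an isomorphism $\Phi\colon N_1^\om\to N_2^\om$ with $\psi_2^\om\circ\Phi=\psi_1^\om$.
\item Suppose that $N_1$ and $N_2$ carry flows $\theta$. Suppose also that there are central projections $z_n\in N_2$ with $\psi_2(z_n)\to1$ and
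\[
z_n\Phi_n(\theta_t(x))=z_n\theta_t(\Phi_n(x))\qquad\text{for }x\in N_1,\ |t|\leq n.
\]
Then $\Phi$ restricts to an equivariant isomorphism from $(N_1)_\theta^\om$ onto $(N_2)_\theta^\om$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). We have
\begin{equation}\label{eq:norms}
\|\Phi_n(x)\|_{\psi_2}^\sharp-\|x\|_{\psi_1}^\sharp\to0
\quad\text{uniformly for }\|x\|\leq1.
\end{equation}
So the isomorphism $(x^n)\mapsto(\Phi_n(x^n))$ between the algebras of bounded sequences maps $\mathscr{I}_\om(N_1)$ onto $\mathscr{I}_\om(N_2)$. It then maps $\mathscr{M}^\om(N_1)$ onto $\mathscr{M}^\om(N_2)$, and (1) follows.

(2). For $|t|\leq n$ we have
\[
\|\theta_t(\Phi_n(x))-\Phi_n(\theta_t(x))\|_{\psi_2}^\sharp\leq3\|x\|\,\psi_2(1-z_n)^{1/2}.
\]
Together with \eqref{eq:norms}, this shows that for every bounded sequence $(x^n)$,
\[
\sup_{|t|\leq1}\Bigl|\,\|\theta_t(\Phi_n(x^n))-\Phi_n(x^n)\|_{\psi_2}^\sharp-\|\theta_t(x^n)-x^n\|_{\psi_1}^\sharp\Bigr|\to0.
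\]
Hence $(x^n)$ is equicontinuous if and only if $(\Phi_n(x^n))$ is. The first estimate also gives $\theta_t^\om\circ\Phi=\Phi\circ\theta_t^\om$.
\end{proof}

\begin{thm}\label{thm:ext}
Let $C$ be a separable extension of a separable properly ergodic flow $A$. Then there is an isomorphism $\Xi\colon M_A^\om\to M_C^\om$ such that
\[
\cE\circ E_{M_C}\circ\Xi=E_{M_A}.
\]
In particular, $(\vph\circ\cE)^\om\circ\Xi=\vph^\om$ for every normal state $\vph$ on $M_A$.
\end{thm}
\begin{proof}
Take $\phi_n$ and $D_n$ from Lemma \ref{lem:tower}, and put $\Phi_n:=\phi_n^Q\colon N_A\to N_C$. We claim that
\begin{equation}\label{eq:conv}
\|\zeta\circ(E\oti\id)\circ\Phi_n-\zeta\|\to0\qquad\text{for all }\zeta\in(N_A)_*.
\end{equation}
By linearity and density, we may assume that $\zeta=h\mu\oti\chi$ with $h\in L^1(Y,\mu)$ and $\chi\in Q_*$. Then $\zeta':=\zeta\circ(E\oti\id)$ equals $(h\circ\pi)\rho\oti\chi$, and
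\[
\|\zeta'\circ\Phi_n-\zeta\|\leq\|\zeta'\circ\Gamma_{a_{\phi_n}}-\zeta'\|+\|\chi\|\,\|(h\circ\pi)\rho-(\phi_n)_*(h\mu)\|.
\]
The second term tends to $0$ by Lemma \ref{lem:tower}~(1). The same lemma gives
\[
\int_Z|e^{-a_{\phi_n}}-1|\,d\rho=\|(\phi_n)_*\mu-\rho\|\to0,
\]
so $a_{\phi_n}\to0$ in measure. Hence the first term tends to $0$ by \eqref{eq:Gamma}. This proves \eqref{eq:conv}.

We have
\[
\Phi_n\circ\theta_t=(\phi_n\circ F_t)^Q\circ(\id\oti\gamma_t),\qquad
\theta_t\circ\Phi_n=(G_t\circ\phi_n)^Q\circ(\id\oti\gamma_t).
\]
For $|t|\leq n$, the inverses of $\phi_n\circ F_t$ and $G_t\circ\phi_n$ agree a.e.\ on $D_n$. By \eqref{eq:local}, the central projections $z_n:=1_{D_n}$ satisfy the identity in Lemma \ref{lem:seq}~(2).

We apply Lemma \ref{lem:seq} with a faithful normal state $\psi_1$ on $N_A$ and with $\psi_2:=\psi_1\circ(E\oti\id)$. It gives an equivariant isomorphism
\[
\Phi\colon(N_A)_\theta^\om\to(N_C)_\theta^\om.
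\]
By \eqref{eq:conv}, it satisfies $(E\oti\id)\circ E_{N_C}\circ\Phi=E_{N_A}$.

Let $\Xi$ be the induced isomorphism of the crossed products by $\R$. By Theorem \ref{thm:To}, these crossed products are $M_A^\om$ and $M_C^\om$. By \eqref{eq:EM}, the normal maps $\cE\circ E_{M_C}\circ\Xi$ and $E_{M_A}$ agree on all $x\lambda(s)$ with $x\in(N_A)_\theta^\om$. Hence they are equal.
\end{proof}

\subsection{Classification theorem}
The opposite direction does not need injectivity.

\begin{lem}\label{lem:central}
Let $M$ be a properly infinite von Neumann algebra with separable predual. Under the inclusion of cores given by $E_M$, we have $\cF(M)\subset\cF(M^\om)$. Moreover, $\cF(M^\om)$ is an extension of $\cF(M)$.
\end{lem}
\begin{proof}
Write $M=N\rti_\theta\R$ for a scaling system. By Theorem \ref{thm:To}, \eqref{eq:EM} and \eqref{eq:nat}, the inclusion of cores is
\[
N\oti B(L^2(\R))\subset N_\theta^\om\oti B(L^2(\R)),
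\]
with the expectation $E_N\oti\id$. A constant sequence from $Z(N)$ commutes with every sequence in $N$. Hence $Z(N)\subset Z(N_\theta^\om)$. The restriction of $E_N$ is an equivariant expectation from $Z(N_\theta^\om)$ onto $Z(N)$.
\end{proof}

We can now state the classification. Part (1) is a direct consequence of known results and is included for completeness.

\begin{thm}\label{thm:main}
Let $M_1$ and $M_2$ be injective factors with separable preduals.
\begin{enumerate}
\item If one of them is not of type III$_0$, then $M_1^\om\cong M_2^\om$ if and only if $M_1\cong M_2$.
\item If both are of type III$_0$, then the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $M_1^{\om_1}\cong M_2^{\om_2}$ for some free ultrafilters $\om_1,\om_2$ on $\N$;
\item the flows of weights $\cF(M_1)$ and $\cF(M_2)$ are similar;
\item $M_1^\om\cong M_2^\om$ for every free ultrafilter $\om$ on $\N$.
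\end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
(1). The ultrapower of a factor that is not of type III$_0$ is a factor of the same type. This is classical for finite factors. It follows from \cite[Lemma 2.8]{MT} for the other semifinite factors, and it is \cite[Theorem 6.11]{AH} in type III. The ultrapower of a type III$_0$ factor is never a factor \cite[Section 6]{AH}. So if $M_1^\om\cong M_2^\om$, then $M_1$ and $M_2$ have the same type, and they are isomorphic by \cite{Co76,Ha}.

(2). Assume (a). Then $\cF(M_1^{\om_1})\cong\cF(M_2^{\om_2})$. By Lemma \ref{lem:central}, this flow is a common extension of $\cF(M_1)$ and $\cF(M_2)$. So (b) holds.

Assume (b). Put $A_i:=\cF(M_i)$, and let $C$ be a separable common extension of $A_1$ and $A_2$. We have $M_i\cong M_{A_i}$, and $M_C$ does not depend on the choice of a state on $C$. Applying Theorem \ref{thm:ext} twice, we obtain
\[
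M_1^\om\cong M_C^\om\cong M_2^\om
\]
for every $\om$. So (c) holds, and (c) implies (a).
\end{proof}

\section{Applications}

\subsection{Theories of injective factors with a state}
A W$^*$-probability space is a von Neumann algebra with a faithful normal state. These spaces form an axiomatizable class in a separable continuous language \cite{Da,GHS}; see also \cite{GH}. The model theoretic ultrapower of $(M,\vph)$ is $(M^\om,\vph^\om)$. The separable models are those with separable predual. The embeddings are the state preserving embeddings that admit a state preserving expectation.

We use two general facts of continuous logic \cite{BBHU}. First, two elementarily equivalent separable structures have a common separable elementary extension. Second, by countable saturation, a separable elementary extension of a structure embeds into its ultrapower along $\om$ by a map that extends the diagonal embedding.

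\begin{thm}\label{thm:states}
Let $M_i$ be an injective type III$_0$ factor with separable predual, and let $\vph_i$ be a faithful normal state on it, $i=1,2$. The following are equivalent:
\begin{enumerate}
\item $(M_1,\vph_1)$ and $(M_2,\vph_2)$ are elementarily equivalent;
\item $\widehat\vph_1$ and $\widehat\vph_2$ have the same Radon--Nikodym law;
\item $(M_1^\om,\vph_1^\om)\cong(M_2^\om,\vph_2^\om)$ for every free ultrafilter $\om$ on $\N$.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2). Let $(P,\chi)$ be a common separable elementary extension, with expectations $E_i\colon P\to M_i$ such that $\chi=\vph_i\circ E_i$. Fix $i$, and embed $(P,\chi)$ into $(M_i^\om,\vph_i^\om)$ over $M_i$. The composite of the expectations $M_i^\om\to P\to M_i$ preserves $\vph_i^\om$, so it equals $E_{M_i}$. Therefore the inclusions of cores
\[
\widetilde{M_i}\subset\widetilde P\subset\widetilde{M_i^\om}
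\]
compose to the inclusion of Lemma \ref{lem:central}. By that lemma, $\cF(M_i)$ commutes with $\widetilde P$, that is, $\cF(M_i)\subset\cF(P)$.

So $\cF(P)$, with the restrictions of $\widetilde E_1$ and $\widetilde E_2$, is a separable common extension of $\cF(M_1)$ and $\cF(M_2)$. By \eqref{eq:hat}, $\widehat\vph_i\circ\widetilde E_i=\widehat\chi$ for $i=1,2$. Lemma \ref{lem:law} now gives (2).

(2)$\Rightarrow$(3). We may assume that $M_i=M_{A_i}$. Since changing the reference state acts as the identity on $A_i$, we may also assume that this state is $\widehat\vph_i$. By Lemma \ref{lem:law}, there is a separable common extension $E_i\colon C\to A_i$ with $\widehat\vph_1\circ E_1=\widehat\vph_2\circ E_2=:\rho$.

Construct $M_C$ with the state $\rho$. Let $\cE_i\colon M_C\to M_i$ be the corresponding expectations, and put $\chi_i:=\vph_i\circ\cE_i$. By Theorem \ref{thm:ext},
\[
(M_i^\om,\vph_i^\om)\cong(M_C^\om,\chi_i^\om),\qquad i=1,2.
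\]
By \eqref{eq:hatext}, $\widehat\chi_1=\rho=\widehat\chi_2$. So Theorem \ref{thm:HS} gives unitaries $u_n\in M_C$ with $\|\chi_1\circ\Ad u_n-\chi_2\|\to0$. Lemma \ref{lem:seq}~(1), applied to the automorphisms $\Ad u_n$, shows that $(M_C^\om,\chi_1^\om)\cong(M_C^\om,\chi_2^\om)$.

(3)$\Rightarrow$(1) is \L o\'s' theorem.
\end{proof}

\subsection{Size and number of the classes}
We first show that the ultrapower always loses information in type III$_0$.

\begin{cor}\label{cor:forget}
Among injective type III$_0$ factors with separable predual, the following hold.
\begin{enumerate}
\item The factors whose flow of weights has an invariant normal state all have the same ultrapower, and no other factor has this ultrapower.
\item For every $M_1$, there is $M_2\not\cong M_1$ with $M_1^\om\cong M_2^\om$.
\end{enumerate}
\end{cor}
\begin{proof}
(1). An invariant normal state on an ergodic flow is faithful. So this follows from Example \ref{exam:pmp} and Theorem \ref{thm:main}.

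(2). The group of eigenvalues of $A:=\cF(M_1)$ is Connes' invariant $T(M_1)$ \cite{CT}. It is Lebesgue null, because $M_1$ is of type III and has separable predual \cite[Section 1.3]{Co73}. Hence there is $\alpha\neq0$ such that no nonzero integer multiple of $\alpha$ is an eigenvalue.

Let $C:=A\oti L^\infty(\mathbb{T})$, where $t\in\R$ acts on $\mathbb{T}$ by the rotation $e^{i\alpha t}$. Expanding an invariant element in a Fourier series, we see that $C$ is ergodic. It is an extension of $A$, so it is properly ergodic. It has the eigenvalue $\alpha$, so it is not isomorphic to $A$. Thus $M_2:=M_C$ is as required.
\end{proof}

The class in (1) contains the factors whose flows are the suspensions of an odometer and of a Bernoulli shift. By \cite{CW}, the first is an Araki--Woods factor and the second is not. So the ultrapower does not detect whether an injective factor is an infinite tensor product of matrix algebras.

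Under the continuum hypothesis, the ultrapowers of separable type II$_1$ factors are classified by their first-order theories \cite{FHS}, and hence by a real parameter. Theorem \ref{thm:states} gives such a classification in type III$_0$ once a state is fixed. The next result shows that this is impossible without a state.

\begin{thm}\label{thm:turb}
There is an explicit family $(M_x)_{x\in\R^\N}$ of injective type III$_0$ factors with separable preduals such that the following hold.
\begin{enumerate}
\item $M_x\cong M_y$ if $x-y\in\ell^1$.
\item $M_x^\om\not\cong M_y^\om$ if $x_j\geq1$ and $y_j\leq0$ for infinitely many $j$.
\end{enumerate}
In particular, these factors have continuum many non-isomorphic ultrapowers. Moreover, there is no Baire measurable assignment $x\mapsto S_x$ of countable structures in a countable language such that $S_x\cong S_y$ if and only if $M_x^\om\cong M_y^\om$.
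\end{thm}
\begin{proof}
Put $d_1:=1$ and $d_{k+1}:=2kd_k$, and let $K:=\varprojlim\Z/d_k\Z$. For $x\in\R^\N$, put
\[
p_{2j-1}(x):=1,\qquad p_{2j}(x):=\min(1,\max(0,x_j)).
\]
Let $u_k$ be the uniform distribution on $\{0,\dots,k-1\}$. Take independent random integers $\xi_k$ with laws $(1-p_k(x))\delta_0+p_k(x)u_k$. Let $\beta_x$ be the law of $\sum_k\xi_kd_k\in K$, and put
\[
\overline\beta_x:=\frac13\sum_{n\in\Z}2^{-|n|}\,\beta_x*\delta_n.
\]

Distinct digit sequences give distinct points of $K$, so $\overline\beta_x$ is non-atomic. It is quasi-invariant under translation by $\Z$. It is also ergodic, because an invariant set is a tail event for $(\xi_k)$. Let $A_x$ be the suspension flow on $K\times[0,1)$ with constant ceiling $1$. It is properly ergodic, and we put $M_x:=M_{A_x}$.

(1). Let $\beta_{x,m}$ be the law of $\sum_{k\geq m}\xi_kd_k$. Since $\beta_x$ is a finite convex combination of integer translates of $\beta_{x,m}$, we have $\beta_{x,m}\ll\overline\beta_x$. If $x-y\in\ell^1$, then for large $m$,
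\[
\|\beta_{x,m}-\beta_{y,m}\|\leq2\sum_{k\geq m}|p_k(x)-p_k(y)|<2.
\]
So the ergodic quasi-invariant measures $\overline\beta_x$ and $\overline\beta_y$ are not mutually singular. Hence they are equivalent, and $A_x=A_y$.

(2). Let $k$ tend to infinity through the numbers $2j$ with $x_j\geq1$ and $y_j\leq0$. Let $\eta$ be the normal state on $A_x$ given by the product of $\beta_x$ and Lebesgue measure. Since $p_k(x)=1$,
\[
\|\eta\circ\theta_{d_k}-\eta\|\leq\|u_k*\delta_1-u_k\|=2/k\to0.
\]
Suppose that $M_x^\om\cong M_y^\om$. By Theorem \ref{thm:main}, $A_x$ and $A_y$ have a common extension. Let $E$ be its expectation onto $A_x$, and let $\eta'$ be the restriction of $\eta\circ E$ to $A_y$. Then $\eta'$ is a normal state, and
\begin{equation}\label{eq:inv}
\|\eta'\circ\theta_{d_k}-\eta'\|\to0.
\end{equation}

On the other hand, $p_k(y)=0$ and $\sum_{l<k}(l-1)d_l<d_k/2$. So $\beta_y$-almost every point is congruent modulo $d_{k+1}$ to an integer in $[0,d_k/2)$. Let $L_k\subset K$ be the set of points congruent modulo $d_{k+1}$ to an integer in $[-d_k/4,3d_k/4)$. Then $(\beta_y*\delta_n)(L_k)=1$ for $|n|\leq d_k/4$. Hence $\overline\beta_y(L_k)\to1$, and by normality $\eta'(1_{L_k\times[0,1)})\to1$. But $L_k$ and $L_k+d_k$ are disjoint. Thus $\|\eta'\circ\theta_{d_k}-\eta'\|\to2$, which contradicts \eqref{eq:inv}.

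Applying (2) to the indicator functions of an almost disjoint family of infinite subsets of $\N$, we obtain continuum many non-isomorphic ultrapowers.

Finally, suppose that an assignment $x\mapsto S_x$ as in the statement exists. By (1), the isomorphism class of $S_x$ is invariant under translation by $\ell^1$. This action on $\R^\N$ is turbulent. By Hjorth's theorem \cite[Chapter 3]{Hj}, the isomorphism class of $S_x$ is then constant on a comeager set. But the pairs $(x,y)$ in (2) form a comeager subset of $\R^\N\times\R^\N$, which is a contradiction.
\end{proof}

\begin{rem}
The injectivity of $Q$ was needed only to identify a given factor with $M_A$. One may take for $Q$ the core of any type III$_1$ factor with separable predual. The proofs of Theorems \ref{thm:main}~(2) and \ref{thm:states} then apply without change to the resulting type III$_0$ factors $M_A$, which need not be injective.

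If two injective type III$_0$ factors carry elementarily equivalent states, then their flows of weights are extensions of a common flow, namely the algebra $A_0$ in the proof of Lemma \ref{lem:law}. We do not know whether such states always exist when the flows of weights are similar.
\end{rem}

\end{document}
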